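\documentclass[11pt,a4paper,leqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,esint}
\usepackage[colorlinks,citecolor=blue]{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{hypothesis}[equation]{Hypothesis}
\newtheorem*{known}{Theorem A}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\newcommand{\ree}{\mathbb R^{n+1}}
\newcommand{\dd}{\mathbb D}
\newcommand{\E}{\mathcal E}
\newcommand{\B}{\mathcal B}
\newcommand{\K}{\mathcal K}
\newcommand{\LL}{\mathcal L}
\newcommand{\RR}{\mathcal R}
\newcommand{\Y}{\mathcal Y}
\newcommand{\T}{\mathbf T}
\newcommand{\mm}{\mathfrak m}
\newcommand{\pp}{\mathfrak p}
\newcommand{\hh}{\mathfrak h}
\newcommand{\sA}{\mathsf A}
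\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\var}{var}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\supp}{supp}

\begin{document}

\title[Dirichlet solvability implies uniform rectifiability]{Dirichlet solvability implies uniform rectifiability for variable coefficient elliptic systems of arbitrary order}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Omega$ be an open set with interior corkscrews and Ahlfors regular boundary, and let $L$ be a strongly elliptic divergence form system of order $2k$ whose coefficients satisfy an $L^1$ Carleson condition. We prove that if the $L^p$ Dirichlet problem is solvable for $L$ and its transpose, then $\partial\Omega$ is uniformly rectifiable. No connectivity is assumed. If $\Omega$ is uniform, it is chord-arc, and in that case the Dahlberg--Kenig--Pipher condition, or just small mean oscillation of the coefficients, suffices.
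\end{abstract}

\maketitle
\tableofcontents

\section{Main result}

For the Laplacian, the geometric meaning of solvability of the Dirichlet problem with $L^p$ data is well understood. In a uniform domain with Ahlfors regular boundary (a 1-sided chord-arc domain, or 1-sided CAD), solvability for some finite $p$ means that harmonic measure is in $A_\infty$. This forces the boundary to be uniformly rectifiable \cite{HMU}, and hence the domain to be chord-arc \cite{AHMNT}. Uniform rectifiability is necessary also without connectivity \cite{HLMN}, and a complete characterization is given in \cite{AHMMT}. The definitions are recalled in Section \ref{s:prelim}.

For variable coefficients some restriction is needed \cite{DM1}. Hofmann, Martell and Toro proved the following.

\begin{known}[\cite{HMT}]
Let $\Omega\subset\ree$, $n\ge2$, be a 1-sided CAD, and let $L=-\dv A\nabla$ be a real scalar elliptic operator satisfying Hypothesis \ref{h:coef} below. If the elliptic measures of $L$ and $L^\top$ are in $A_\infty$, then $\Omega$ is chord-arc.
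\end{known}

This has since been strengthened in two ways. Hofmann, Martell, Mayboroda, Toro and Zhao \cite{HMMTZ} reached the Dahlberg--Kenig--Pipher (DKP) class, in which $|\nabla A|^2\dist(X,\partial\Omega)\,dX$ is a Carleson measure. They also treated symmetric coefficients of small mean oscillation in bounded domains. Azzam, Garnett, Mourgoglou and Tolsa \cite{AGMT}, and then Cao, Hidalgo-Palencia and Martell \cite{CHM}, kept an $L^1$ Carleson condition and obtained uniform rectifiability without connectivity. All these results concern one real equation of second order, and their proofs use the positivity of elliptic measure and of the Green function. Here we treat systems of any order, with the coefficients of Theorem A, and without connectivity.

Fix $n,m,k\ge1$. Let $\Omega\subset\ree$ be open, with $E:=\partial\Omega$ Ahlfors regular, and put $\sigma=H^n|_E$ and $\delta=\dist(\cdot,E)$. For $\mathbb R^m$-valued $u$, the array $\nabla^iu$ takes values in the Euclidean space $V_i$ of $\mathbb R^m$-valued symmetric $i$-tensors. We write $D=\nabla^k$. Let $A:\Omega\to\operatorname{End}(V_k)$ be measurable, set $\E(u,z)=\int_\Omega A\,Du\cdot Dz$, and assume throughout that
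\begin{equation}\label{e:ell}
|A|\le\Lambda,\qquad \E(z,z)\ge\Lambda^{-1}\|Dz\|_2^2\quad\text{for all }z\in C_0^\infty(\Omega;\mathbb R^m).
\end{equation}
The form $\E$ defines $L=(-\dv)^kAD$, and $L^\top$ is the operator with coefficients $A^\top$. Complex systems are included, by separating real and imaginary parts.

Let $\Y=\Y(\Omega)$ be the completion of $C_0^\infty(\Omega;\mathbb R^m)$ in the norm $\|Dz\|_2$. For $\varphi\in C_0^\infty(\ree;\mathbb R^m)$, let $u_\varphi\in\varphi+\Y$ be the weak solution of $Lu=0$ in $\Omega$. Set
\[
N_*f(x)=\sup_{X\in\Omega,\ |X-x|<2\delta(X)}\Big(\fint_{B(X,\delta(X)/2)}|f|^2\Big)^{1/2},\qquad x\in E.
\]

\begin{hypothesis}\label{h:coef}
$A$ is locally Lipschitz in $\Omega$, $|\nabla A|\le C_A/\delta$, and
\[
\int_{B(x,r)\cap\Omega}|\nabla A|\,dX\le C_A\,r^n,\qquad x\in E,\quad 0<r<\diam E.
\]
\end{hypothesis}

\begin{hypothesis}\label{h:dir}
There are $p\in(1,\infty)$ and $C_p$ such that
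\[
\|N_*(\nabla^{k-1}u_\varphi)\|_{L^p(\sigma)}\le C_p\|\nabla^{k-1}\varphi\|_{L^p(\sigma)},\qquad\varphi\in C_0^\infty(\ree;\mathbb R^m).
\]
\end{hypothesis}

In the setting of Theorem A, Hypothesis \ref{h:dir} is equivalent to the $A_\infty$ property; see \cite[Section 1]{HMT}. For $k\ge2$ it is the usual estimate for the Dirichlet problem. It holds with $p=2$ in Lipschitz domains for the bi-Laplacian \cite{DKV} and for real scalar operators with constant coefficients \cite{PV}.

\begin{theorem}\label{t:main}
Let $\Omega\subset\ree$ be an open set which satisfies the Corkscrew condition and has Ahlfors regular boundary. Let $L$ be a system of order $2k$ satisfying \eqref{e:ell} and Hypothesis \ref{h:coef}. If $L$ and $L^\top$ satisfy Hypothesis \ref{h:dir}, possibly with different exponents, then $\partial\Omega$ is uniformly rectifiable. In particular, if $\Omega$ is a 1-sided CAD, then it is chord-arc.
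\end{theorem}

In uniform domains much less is needed of the coefficients. Let $\osc_A(X)$ be the mean oscillation of $A$ on $B(X,\delta(X)/2)$.

\begin{theorem}\label{t:unif}
Let $\Omega$ be a 1-sided CAD, let $A$ satisfy \eqref{e:ell}, and suppose that $L$ and $L^\top$ satisfy Hypothesis \ref{h:dir}. There is $\eps_0>0$, depending only on $n,m,k$ and the constants in these assumptions, with the following property. Suppose that for some $c_A>0$ every ball $B(x,r)$, $x\in E$, $r<\diam E$, contains a ball $B(y,s)$ with $y\in E$, $s\ge c_Ar$ and
\begin{equation}\label{e:osc}
s^{-n-1}\int_{B(y,s)\cap\Omega}\osc_A\,dX\le\eps_0 .
\end{equation}
Then $\Omega$ is chord-arc. For a single real or complex equation, the assumption on $L^\top$ may be omitted.
\end{theorem}

\begin{remark}
The condition in Theorem \ref{t:unif} holds for every $\eps_0$ if $\osc_A^a\,dX/\delta$ is a Carleson measure for some $a\in[1,\infty)$. Indeed, the $a$-th power of the left side of \eqref{e:osc} then has integral $O(r^n)$ with respect to $d\sigma(y)\,ds/s$ over $|y-x|<r/2$, $s<r/2$. By Poincar\'e's inequality, the case $a=2$ covers DKP coefficients.
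\end{remark}

\begin{remark}
We know of no earlier result of this type for $k\ge2$, even for $\Delta^2$ in a uniform domain, nor for variable coefficient systems without connectivity. Like Theorem A, Theorem \ref{t:main} involves both $L$ and $L^\top$; for one real second order equation a single assumption suffices \cite{CHM}. We do not prove Theorem \ref{t:main} under the DKP condition, and we claim no converse.
\end{remark}

The proof verifies the local convexity criterion of David and Semmes \cite{DS}. If it fails, there are many nested layers of nonconvex cubes, as in \cite{NTV}. On each layer we place a source, built from a one-scale version of the width functions of \cite{ACP}. An argument of James \cite{Ja} in uniformly convex spaces gives two averages of the resulting Green potentials which nearly agree at the boundary. A Rellich identity shows that this is impossible. The gradient bounds for potentials, which in \cite{HMT} come from positivity, are obtained by a good-$\lambda$ inequality. Where the gradient is large the boundary follows a Lipschitz graph, and there we can estimate a Levi parametrix. Layers and width functions are also used by Merlo \cite{Me}, who announces with Mourgoglou that solvability of the regularity problem implies uniform rectifiability. Theorem \ref{t:unif} follows from Theorem \ref{t:main} by a blow-up in the spirit of \cite{HMMTZ,DM2}.

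Section \ref{s:prelim} collects background and Section \ref{s:aux} three compactness lemmas. Theorem \ref{t:main} is proved in Section \ref{s:main}, and Theorem \ref{t:unif} in Section \ref{s:unif}.

\section{Preliminaries}\label{s:prelim}

\subsection{Notation and conventions}
Implicit constants depend on $n,m,k$ and the constants in the hypotheses; subscripts indicate further dependence. We write $M$ for the Hardy--Littlewood maximal operator on $(E,\sigma)$, $\langle b\rangle_Q=\fint_Qb\,d\sigma$, and $\bar A=A1_\Omega$. The exponent $q>1$ is the minimum of $2$ and the conjugates of the exponents in Hypothesis \ref{h:dir} for $L$ and $L^\top$. We regard $V_k$ as a subspace of $\operatorname{Hom}(\ree,V_{k-1})$. For $\xi\ne0$ put
\[
V_\xi=\{a\otimes\xi^{\otimes k}:a\in\mathbb R^m\}=V_k\cap\{b\otimes\xi:b\in V_{k-1}\}.
\]
Let $\K$ be the compact convex set of $\sA\in\operatorname{End}(V_k)$ with $|\sA|\le\Lambda$ and $\sA T\cdot T\ge\Lambda^{-1}|T|^2$ for $T\in\bigcup_\xi V_\xi$. By \eqref{e:ell}, $A(X)\in\K$ at each point of continuity. Hypothesis \ref{h:coef} is in force until the end of Section \ref{s:main}.

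\subsection{Some definitions}
The closed set $E$ is \emph{Ahlfors regular} (AR) if $\sigma(B(x,r))\approx r^n$ for $x\in E$ and $0<r<\diam E$. It is \emph{uniformly rectifiable} (UR) if moreover a fixed proportion of each $E\cap B(x,r)$ lies in the image of an $n$-ball of radius $r$ under a map with uniformly bounded Lipschitz constant.

An open set satisfies the \emph{Corkscrew condition} if its intersection with each such $B(x,r)$ contains a ball of radius $cr$. It satisfies the \emph{Harnack Chain condition} if any two of its points with $|X-X'|\le t\min(\delta(X),\delta(X'))$ are joined by a chain of at most $C(t)$ overlapping balls in the set, with diameters comparable to their distances to $E$. A \emph{1-sided CAD} satisfies both conditions and has AR boundary. It is \emph{chord-arc} if $\ree\setminus\overline\Omega$ also satisfies the Corkscrew condition. By \cite{AHMNT}, a 1-sided CAD with UR boundary is chord-arc.

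We often use the following standard compactness. If $E_j\ni0$ are uniformly AR and $\diam E_j\ge1$, then along a subsequence $E_j\to E_\infty$ locally in Hausdorff distance and $\sigma_j\rightharpoonup\mu$, where $E_\infty$ is AR and $\mu\approx H^n|_{E_\infty}$.

\subsection{Dyadic grids and trees}
Let $\dd$ be a dyadic grid on $E$ \cite{Ch,DS}, with side lengths $\ell(Q)\le\diam E$. Thus $\diam Q\lesssim\ell(Q)$, each $Q$ has a center $x_Q$ with $E\cap B(x_Q,a_0\ell(Q))\subset Q$, and
\begin{equation}\label{e:thin}
\sigma\{x\in Q:\dist(x,E\setminus Q)\le\tau\ell(Q)\}\lesssim\tau^{a_1}\sigma(Q),
\end{equation}
where $a_0,a_1\in(0,1)$. Put $B_Q=B(x_Q,a_0\ell(Q)/2)$; disjoint cubes have disjoint balls. Put $B_Q^*=B(x_Q,C_*\ell(Q))$, with $C_*$ so large that $B_Q^*$ contains the $2\ell(Q)$-neighborhood of $Q$ and the balls $B^*_{Q'}$ of its children.

We write $\dd_R$ for the family of subcubes of $R$. The \emph{mass} of a family $\B\subset\dd$ is $\sum_{Q\in\B}\sigma(Q)$. A \emph{tree} is a family with a largest cube, its top, which contains every cube between the top and any of its members.

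A cube $I$ is \emph{$\eps$-nonconvex} if there are $y_I\in I$ and $z_I\in E$ with
\[
|z_I-y_I|\le\ell(I),\qquad\dist\big(\tfrac12(y_I+z_I),E\big)\ge\eps\ell(I).
\]

\begin{lemma}[{\cite[Part I, Corollary 2.10]{DS}}]\label{l:lcv}
If for all $\eps>0$ and $R_0\in\dd$ the $\eps$-nonconvex cubes of $\dd_{R_0}$ have mass at most $C_\eps\sigma(R_0)$, then $E$ is UR.
\end{lemma}

(A bounded set is reduced to an unbounded one by adding a hyperplane at distance $\diam E$.) Packing estimates will come from a variant of \cite[Lemma 3.12]{HMT}.

\begin{lemma}\label{l:pack}
Let $\B\subset\dd_{R_0}$. Suppose that each $R\in\B$ has a subset $E_R$, with $\sigma(E_R)\ge c\sigma(R)$, such that the cubes of $\B\cap\dd_R$ meeting $E_R$ have mass at most $C\sigma(R)$. Then $\B$ has mass at most $Cc^{-1}\sigma(R_0)$.
\end{lemma}

\begin{proof}
Start from the maximal cubes of $\B$, and pass repeatedly from $R$ to the maximal cubes of $\B\cap\dd_R$ which miss $E_R$. The $i$-th family so obtained has mass at most $(1-c)^i\sigma(R_0)$.
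\end{proof}

\subsection{Uniform convexity and singular integrals}

\begin{lemma}[cf.\ \cite{Ja}]\label{l:james}
Given $\eps'>0$ there is $N_0=N_0(\eps',q)$ with the following property. If $x_1,\dots,x_{N_0}$ lie in the unit ball of an $L^q$ space of Hilbert-valued functions, then there are nonempty index sets $\alpha,\beta$, with $\max\alpha<\min\beta$, whose arithmetic means satisfy $\|x_\alpha-x_\beta\|\le\eps'$.
\end{lemma}

\begin{proof}
Otherwise uniform convexity shows, by induction on $s$, that the means over dyadic blocks of length $2^s$ have norm at most $(1-c)^s$, where $c=c(\eps',q)>0$. This is absurd once $2(1-c)^s<\eps'$ and $N_0\ge 2^{s+1}$.
\end{proof}

Fix $\phi\in C_0^\infty(B(0,1))$ with integral $1$, and put $\phi_r=r^{-n-1}\phi(\cdot/r)$ and $S_rf=\phi_r*f$. An \emph{odd kernel} is a smooth odd function on $\ree\setminus\{0\}$, homogeneous of degree $-n$. Odd kernels correspond to smooth odd Fourier multipliers which are homogeneous of degree $-1$.

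\begin{lemma}\label{l:weak}
Let $\Sigma$ be the graph of a $1$-Lipschitz function over a hyperplane. Let $\Gamma_Y$ be odd kernels depending measurably on $Y$, each of whose derivatives is bounded on the unit sphere uniformly in $Y$. For every finite measure $\rho$ on $\ree$,
\[
H^n\Big\{y\in\Sigma:\ \sup_{r>0}\Big|\int(S_r\Gamma_Y)(y-Y)\,d\rho(Y)\Big|>t\Big\}\lesssim\frac{\|\rho\|}{t}.
\]
\end{lemma}

\begin{proof}
A fixed odd kernel defines a bounded operator on $L^2(\Sigma)$, with norm controlled by finitely many derivatives \cite{CMM,Da}. Its maximal truncation therefore maps finite measures on $\ree$ to $L^{1,\infty}(\Sigma)$ \cite[Chapter 2]{To}. Mollification and truncation differ by $O(\sup_rr^{-n}|\rho|(B(y,r)))$, which obeys the same bound. In general, expand $\Gamma_Y$ in odd spherical harmonics and absorb the coefficients into $\rho$. They decay rapidly, uniformly in $Y$, so the weak type bounds can be summed.
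\end{proof}

\subsection{PDE estimates}
For a ball $B$ one has the trace inequality $\int_{B\cap E}|f-\fint_Bf|\,d\sigma\lesssim\int_B|\nabla f|$ \cite{MZ}. Together with the usual Poincar\'e inequality it gives
\begin{equation}\label{e:poinc}
\|\nabla^iz\|_{L^s(B(x,r))}\lesssim r\|\nabla^{i+1}z\|_{L^s(B(x,r))}
\end{equation}
for $z\in\Y$, $x\in E$, $r\lesssim\diam E$, $i<k$ and $s=1,2$. In particular $\Y\subset W^{k,2}_{\rm loc}(\ree)$, and its elements vanish a.e.\ outside $\Omega$.

The \emph{potential} of a bounded, compactly supported, $V_{k-1}$-valued function $F$ is the $w\in\Y$ with
\[
\E(z,w)=\int_\Omega F\cdot\nabla^{k-1}z,\qquad z\in\Y.
\]
If $|F|\le C_F/\delta$ and $B=B(X,\delta(X)/2)\subset\Omega$, interior regularity for Lipschitz coefficients \cite[Chapter 6]{Mo} gives
\begin{equation}\label{e:int}
\sup_{\frac12B}|Dw|+\delta(X)\Big(\fint_{\frac12B}|\nabla^{k+1}w|^2\Big)^{1/2}\lesssim\fint_B|Dw|+C_F .
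\end{equation}
We measure gradients by
\[
\mm_Q(w)=\sup_{r\ge\ell(Q)}\Big(\fint_{B(x_Q,r)}|Dw|^2\Big)^{1/2}.
\]

Let $\mathcal Cf(x)=\sup_{r<\diam E}r^{-n-1}\int_{B(x,r)\cap\Omega}|f|$. Fubini's theorem gives $\mathcal Cf\lesssim M(N_*f)$, so Hypothesis \ref{h:dir} implies
\begin{equation}\label{e:dir}
\|\mathcal C(\nabla^{k-1}u_\varphi)\|_{L^p(\sigma)}\lesssim\|\nabla^{k-1}\varphi\|_{L^p(\sigma)}.
\end{equation}
The proof of Theorem \ref{t:main} uses Hypothesis \ref{h:dir} only through \eqref{e:dir}.

Let $R\in\dd$ with $2C_*\ell(R)<\diam E$. We call $F$ \emph{$R$-admissible} if $|F|\le\sum_{I\in\mathcal F}\ell(I)^{-1}1_{B_I^*}$ for some finite disjoint family $\mathcal F\subset\dd_R$.

\begin{lemma}\label{l:pot}
Let $F$ be $R$-admissible, with potential $w$. Then:
\begin{enumerate}
\item[(i)] $|F|\lesssim1/\delta$, and $\int_{B(x,r)}|F|\lesssim r^n$ for $x\in E$, $r>0$;
\item[(ii)] $\|Dw\|_2^2\lesssim\sigma(R)\max_{I\in\mathcal F}\ell(I)$;
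\item[(iii)] $\mm_Q(w)\lesssim1+\max_{Q\subset Q'\subset R}\fint_{B^*_{Q'}}|Dw|$ for $Q\in\dd_R$;
\item[(iv)] there is a \emph{flux} $g\in L^{p'}(\sigma;V_{k-1})$ with $\|g\|_{p'}\lesssim\sigma(R)^{1/p'}$ and
\begin{equation}\label{e:flux}
\E(\varphi,w)=\int_\Omega F\cdot\nabla^{k-1}\varphi-\int g\cdot\nabla^{k-1}\varphi\,d\sigma,\qquad\varphi\in C_0^\infty(\ree;\mathbb R^m).
\end{equation}
\end{enumerate}
\end{lemma}

\begin{proof}
Consider the $I\in\mathcal F$ for which $B_I^*$ meets $B(x,r)$. Those with $\ell(I)\le r$ have mass $\lesssim r^n$, and there are boundedly many of each larger size. This gives (i), and also $\|\sum1_{B_I^*}\|_2^2\lesssim\sum\ell(I)^{n+1}$ for any subfamily. By \eqref{e:poinc}, $\ell(I)^{-1}\int_{B_I^*}|\nabla^{k-1}z|\lesssim\int_{B_I^*}|Dz|$ for $z\in\Y$. We obtain (ii), as well as $|\E(z,w)|\lesssim r^{(n+1)/2}\|Dz\|_2$ when $z\in\Y$ is supported in $B(x,2r)$, $x\in E$, $r\le\ell(R)$.

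For (iii), let $J(r)$ and $J_0(r)$ be the $L^2$ averages over $B(x_Q,r)$ of $|Dw|$ and of $\sum_{i<k}r^{i-k}|\nabla^iw|$. Let $\chi$ be a cutoff between $B(x_Q,r)$ and $B(x_Q,2r)$. Applying \eqref{e:ell} to $\chi w$ and comparing with $\E(\chi^2w,w)$, we get
\[
J(r)^2\lesssim\big(J(2r)+J_0(2r)\big)\big(1+J_0(2r)\big).
\]
By interpolation and \eqref{e:poinc}, $J_0(2r)\le\theta J(2r)+C_\theta\fint_{B(x_Q,2r)}|Dw|$ for any $\theta>0$. Hence
\[
J(r)\le\tfrac12J(2r)+C+C\fint_{B(x_Q,2r)}|Dw|.
\]
Iterate until the radius exceeds $\ell(R)$, where $J\lesssim1$ by (ii).

For (iv), $\E(u_\varphi,w)=0$ and $\varphi-u_\varphi\in\Y$, so $\E(\varphi,w)=\int_\Omega F\cdot\nabla^{k-1}(\varphi-u_\varphi)$. Moreover
\[
\Big|\int_\Omega F\cdot\nabla^{k-1}u_\varphi\Big|\lesssim\int_R\mathcal C(\nabla^{k-1}u_\varphi)\,d\sigma\lesssim\sigma(R)^{1/p'}\|\nabla^{k-1}\varphi\|_{L^p(\sigma)}.
\]
The Hahn--Banach theorem provides $g$.
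\end{proof}

\section{Auxiliary results}\label{s:aux}

We first locate trees on which the coefficients are almost constant, even across the boundary.

\begin{definition}
Let $0<\eta<1$. A cube $Q$ is \emph{$\eta$-frozen} if $\ell(Q)\le\eta\diam E$ and there is $A_Q\in\K$ with
\[
\int_{B(x_Q,\ell(Q)/\eta)}|\bar A-A_Q|\,dX\le\eta\,\ell(Q)^{n+1}.
\]
Let $\var_\eta(Q)$ be $\sigma(Q)^{-1}$ times the integral of $|\nabla A|$ over $\Omega\cap B(x_Q,\ell(Q)/\eta)\cap\{\delta\ge\eta\ell(Q)\}$. A tree $\T$ is \emph{$\eta$-calm} if its cubes are $\eta$-frozen and $\sum_{Q\in\T}\var_\eta(Q)1_Q\le\eta$.
\end{definition}

Both conditions become stronger as $\eta$ decreases. Since $\bar A=0$ off $\Omega$, a frozen cube satisfies
\begin{equation}\label{e:ext}
|B(x_Q,\ell(Q)/\eta)\setminus\Omega|\lesssim\eta\,\ell(Q)^{n+1}.
\end{equation}

\begin{lemma}\label{l:calm}
Let $\eps,\eta\in(0,1)$ and $R_0\in\dd$. There is a collection of $\eta$-calm trees in $\dd_{R_0}$ whose tops have mass $\lesssim_{\eps,\eta}\sigma(R_0)$, and such that the $\eps$-nonconvex cubes of $\dd_{R_0}$ outside these trees have mass $\lesssim_{\eps,\eta}\sigma(R_0)$.
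\end{lemma}

\begin{proof}
Let $\mathbf a$ be the vector formed by the entries of $\bar A$ and their squares, and let $\rho=\nabla\mathbf a$ in the sense of distributions on $\ree$. Cut $\mathbf a$ off at distance $t$ from $E$ and let $t\to0$. Since $|B(x,r)\cap\{\delta<2t\}|\lesssim tr^n$, Hypothesis \ref{h:coef} shows that $\rho$ is a measure with $|\rho|(B(x,r))\lesssim r^n$ for $x\in E$. In particular its restriction to $E$ has a bounded density $\varpi_0$ with respect to $\sigma$.

Assign each Whitney cube of $\Omega$ to a nearest cube $Q\in\dd$ of the same side length, if there is one, and let $U_Q$ be the union of those assigned to $Q$. Put
\[
T_Q=Q\cup\bigcup_{Q'\in\dd_Q}U_{Q'},\qquad c_Q=\frac{\rho(T_Q)}{\sigma(Q)},\qquad\varpi=\varpi_01_{R_0}+\sum_{Q\in\dd_{R_0}}\frac{\rho(U_Q)}{\sigma(Q)}1_Q .
\]
The $c_Q$ are bounded, $\|\varpi\|_2^2\lesssim\sigma(R_0)$ by Carleson's embedding theorem, and
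\[
c_Q=\langle\varpi\rangle_Q-\sum_{Q\subsetneq Q'\subset R_0}\rho(U_{Q'})/\sigma(Q').
\]

Let $j\ge1/\eta$ be large. We partition $\dd_{R_0}$ into trees, starting from $R_0$. Below a top $R$, the next tops are the maximal $Q\subsetneq R$ with
\[
|c_Q-c_R|>1/j\qquad\text{or}\qquad\sum_{Q\subset Q'\subset R}\var_{1/j}(Q')>1/j.
\]
For such $Q$, either $|\langle\varpi\rangle_Q-\langle\varpi\rangle_R|>1/(2j)$ or the last sum is $\gtrsim1/j$. Orthogonality of martingale differences and Hypothesis \ref{h:coef} show that the tops have mass $\lesssim_j\sigma(R_0)$.

Call $Q$ \emph{regular} if $j\ell(Q)\le\diam E$ and its tree contains every $Q'\in\dd$ with $\ell(Q)/j\le\ell(Q')\le\ell(Q)$ and $\dist(Q,Q')\le j\ell(Q)$. If such a $Q'$ is not in the tree, some top $R$ contains exactly one of $Q,Q'$. By \eqref{e:thin}, the cubes $Q$ related in this way to a given $R$ have mass $\lesssim_j\sigma(R)$. So the irregular cubes have mass $\lesssim_j\sigma(R_0)$.

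We claim that, for $j$ large in terms of $\eps$ and $\eta$, if a tree contains a regular $\eps$-nonconvex cube, then all its regular cubes are $\eta$-frozen. The lemma follows: keep these trees and delete their irregular cubes. The new tops so created are children of irregular cubes.

To prove the claim, let $j\to\infty$ along any sequence of configurations with uniform constants, and let $Q_j$ be regular. Rescale so that $x_{Q_j}=0$ and $\ell(Q_j)=1$. Along a subsequence $\sigma_j\rightharpoonup\mu$, $c_{Q_j}\to c$, and $\mathbf a_j\to\mathbf a_\infty$ in $L^1_{\rm loc}$ by $BV$ compactness. Fix a ball and an integer $s\ge0$. The boxes $T_{Q'}$ with $\ell(Q')=2^{-s}$ which meet the ball satisfy $\rho_j(T_{Q'})=(c+o(1))\sigma_j(Q')$, and the rest of the ball has $|\rho_j|$-measure $o(1)$. As $s$ is arbitrary, $\nabla\mathbf a_\infty=c\mu$.

If $c=0$, then $\bar A_j$ converges to a constant, which is in $\K$ by the Corkscrew condition. So $Q_j$ is eventually $\eta$-frozen. Since $c_Q$ varies by at most $2/j$ in a tree, it remains to see that $c=0$ when the $Q_j$ are $\eps$-nonconvex.

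Suppose not. Then some entry $f$ of $\lim\bar A_j$ has $\nabla f=c'\mu$ with $c'\ne0$, and $\nabla f^2=c''\mu$. Thus $f$ depends only on $c'\cdot X$, and $\mu$ is invariant under translations orthogonal to $c'$. Being AR, $\supp\mu$ is a finite union of parallel hyperplanes. Across each of them $f$ increases strictly, from $f^-$ to $f^+$, and $c''=(f^-+f^+)c'$. Hence there is only one hyperplane, which contradicts nonconvexity.
\end{proof}

The following covering will be used twice. Let $\T$ be $\eta$-calm with $\eta$ small, let $R\in\T$, and let $\mathcal P\subset\T\cap\dd_R$ be a nonempty finite disjoint family. The function
\begin{equation}\label{e:d}
d(X)=\min_{P\in\mathcal P}\big(\ell(P)+|X-x_P|\big)
\end{equation}
is $1$-Lipschitz and at least $\delta$. Choose balls $B_s=B(X_s,d_s/10)$, with $d_s=d(X_s)$, such that the $\frac14B_s$ cover $\ree$ and the $5B_s$ have bounded overlap.

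Call $s$ \emph{relevant} if $d_s\le C\ell(R)$, where $C\ge3$ is fixed so that all balls meeting $B_R^*$ are included. For relevant $s$, an ancestor $Q_s\subset R$ of a minimizing cube in \eqref{e:d} satisfies $\ell(Q_s)\approx d_s$ and $|X_s-x_{Q_s}|\lesssim d_s$. Write $s\in\mathcal S_\partial$ if $s$ is relevant and $2B_s$ meets $E$, and $s\in\mathcal S_\circ$ for the other relevant $s$. By \eqref{e:ext}, $2B_s\subset\Omega$ for $s\in\mathcal S_\circ$.

Given numbers $t_Q\ge0$, put $t^\sharp=\sup_{Q\in\T\cap\dd_R}t_Q1_Q$. Then
\begin{equation}\label{e:balls}
\sum_{s\in\mathcal S_\partial}d_s^n\,t_{Q_s}^q\lesssim\int_R(t^\sharp)^q\,d\sigma,\qquad
\sum_{s\in\mathcal S_\circ}t_{Q_s}\int_{B_s}|\nabla A|\lesssim\eta\int_Rt^\sharp\,d\sigma .
\end{equation}
The first bound holds because $\sigma(3B_s)\gtrsim d_s^n$ and $t_{Q_s}\lesssim Mt^\sharp$ on $E\cap3B_s$. The second holds because $B_s$ lies in the region defining $\var_\eta(Q_s)$.

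Next we show that a potential which nearly solves the equation across the boundary is nearly a polynomial.

\begin{lemma}\label{l:poly}
Given $M_0\ge1$ and $\vartheta\in(0,1)$ there is $K\ge1$ with the following property. Let $w$ be the potential of a function $F$ with $|F|\le M_0/\delta$. Let $Q$ be $K^{-1}$-frozen, put $\ell=\ell(Q)$, and suppose that $\mm_Q(w)\le M_0$ and
\begin{equation}\label{e:weaksol}
|\E(\varphi,w)|\le\ell^n/K\quad\text{whenever }\varphi\in C_0^\infty(B(x_Q,K\ell)),\ |D\varphi|\le1/\ell .
\end{equation}
Then there is a polynomial $\pp$ of degree at most $k$ such that
\[
\fint_{B_Q^*}|\nabla^i(w-\pp)|\le\vartheta\ell^{k-i}\quad(i\le k),\qquad
\sup_{E\cap B_Q^*}|\nabla^i\pp|\le\vartheta\ell^{k-i}\quad(i<k).
\]
In particular $|\nabla^i\pp|\lesssim M_0\ell^{k-i}$ on $B_Q^*$.
\end{lemma}

\begin{proof}
Take counterexamples with $K=j\to\infty$, $x_Q=0$ and $\ell=1$. Along a subsequence $E_j\to E_\infty$ and $\bar A_j\to\sA\in\K$ in $L^2_{\rm loc}$. By \eqref{e:poinc} we may also assume that $w_j\rightharpoonup\pp$ in $W^{k,2}_{\rm loc}$. The convergence is strong in $W^{k,1}_{\rm loc}$: use \eqref{e:int} away from the null set $E_\infty$, and the $L^2$ bound near it.

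By \eqref{e:weaksol}, $\pp$ solves an elliptic system with constant coefficients in $\ree$. As $D\pp$ has bounded averages over large balls, it is constant. Passing to the limit in \eqref{e:poinc} and letting $r\to0$, we find that $\nabla^i\pp=0$ on $E_\infty$ for $i<k$. So $\pp$ has the required properties for large $j$, a contradiction.
\end{proof}

When $k\ge2$, a nonzero constant flux can act trivially in \eqref{e:flux}. The last lemma finds components of the flux which are always detected.

\begin{lemma}\label{l:rank}
Given $\eps_1>0$, there are a finite set $\Xi$ of unit vectors and a constant $C$ with the following property. For $x\in E$ and $r\le\diam E$ there are $\xi\in\Xi$ and a scalar $\psi\in C_0^\infty(B(x,r))$ with
\[
|\nabla^i\psi|\le Cr^{k-1-i}\quad(i\le2k),\qquad\Big|r^{-n}\int\nabla^{k-1}\psi\,d\sigma-\xi^{\otimes(k-1)}\Big|<\eps_1 .
\]
\end{lemma}

\begin{proof}
Let $\Xi$ be a fine net. By scaling and compactness, it suffices to find, for each weak limit $\mu$ of rescaled surface measures, a unit vector $\xi$ such that $\xi^{\otimes(k-1)}$ lies in the linear space $\{\int\nabla^{k-1}\psi\,d\mu:\psi\in C_0^\infty(B(0,1))\}$.

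The annihilator of this space consists of the homogeneous polynomials $\pi$ of degree $k-1$ with $\pi(\partial)\mu=0$ in $B(0,1)$. Let $\{\pi_i\}$ be a basis. If the $\pi_i$ had no common zero on the sphere, $\sum\pi_i(\partial)^2$ would be elliptic and $\mu$ would be smooth. But $\mu$ is nonzero and singular in $B(0,1)$. A common zero is the required $\xi$.
\end{proof}

\section{Proof of the main result}\label{s:main}

The next proposition replaces the comparison of the Green function with the distance to the boundary in \cite{HMT}. Its proof is given in Section \ref{s:grad}.

\begin{proposition}\label{p:grad}
There is $\eta_0>0$ such that the following holds uniformly for $\eta\le\eta_0$. If $\T$ is $\eta$-calm, $R\in\T$, and $w$ is the potential of an $R$-admissible function, then
\[
\int_R\Big(\sup_{Q\in\T\cap\dd_R}\mm_Q(w)1_Q\Big)^q\,d\sigma\lesssim\sigma(R).
\]
\end{proposition}

\subsection{A test function, and reductions}
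Fix a unit vector $a\in\mathbb R^m$. We begin with a test function adapted to a given direction, in the manner of \cite{AHLMT}. This is the only place where the hypothesis on $L^\top$ is used.

\begin{lemma}\label{l:test}
There is $c_1>0$ with the following property. Let $\T$ be $\eta$-calm, $\eta\le\eta_0$, let $R\in\T$ and $|\xi|=1$, and put $\zeta=a\otimes\xi^{\otimes(k-1)}$. There are $v\in\Y$ satisfying \eqref{e:int} with $C_F\lesssim1$, a function $b$ on $E$, and a set $E_R\subset R$ with $\sigma(E_R)\ge c_1\sigma(R)$, such that every $Q\in\T\cap\dd_R$ meeting $E_R$ satisfies
\begin{equation}\label{e:vbound}
\mm_Q(v)+\langle|b|\rangle_Q\le1/c_1 .
\end{equation}
If in addition $\ell(Q)\le c_1\ell(R)$, then $|\langle b\rangle_Q\cdot\zeta|\ge c_1$ and
\begin{equation}\label{e:veq}
\E(v,\varphi)=-\int b\cdot\nabla^{k-1}\varphi\,d\sigma,\qquad\varphi\in C_0^\infty(B_Q^*;\mathbb R^m).
\end{equation}
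\end{lemma}

\begin{proof}
Normalize $\ell(R)=1$. Take a standard cutoff $\varphi_0\in C_0^\infty(B_R)$ equal to $1$ on $\frac12B_R$, and a large $\omega$. Let $f(X)=\varphi_0(X)\cos(\omega\,\xi\cdot X+\theta)$, with $\theta\in\{0,\pi/2\}$ chosen so that $\int f^2d\sigma\gtrsim1$. For a suitable phase $\theta'$, the function $\varphi=\omega^{1-k}\varphi_0\cos(\omega\,\xi\cdot X+\theta')\,a$ satisfies $\nabla^{k-1}\varphi=f\zeta+O(1/\omega)$.

Let $t$ be a small dyadic number, and let $P$ run over the subcubes of $R$ of length $t$. Choose balls $O_P\subset B_P\cap\Omega$ whose radii and distances to $E$ are $\approx t$, and put
\[
F=\sum_Pf(x_P)\,\frac{\sigma(P)}{|O_P|}\,1_{O_P}\,\zeta .
\]
This is a bounded multiple of an $R$-admissible function. Let $v$ and $b$ be its potential and flux for the transposed form, so that
\[
\int b\cdot\nabla^{k-1}\varphi\,d\sigma=\int F\cdot\nabla^{k-1}\varphi-\E(v,\varphi).
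\]
By Lemma \ref{l:pot}, $\|b\|_{L^q(R)}\lesssim1$ and $\|Dv\|_2\lesssim t^{1/2}$. Therefore
\[
\sum_Pf(x_P)\,\sigma(P)\,\langle b\rangle_P\cdot\zeta=\int f^2\,d\sigma+O(1/\omega)+O_\omega(t^{1/2}).
\]
Fix $\omega$ and then $t$ so that the right side is at least $2c\,\sigma(R)$, with $c\approx1$.

Remove from $R$ the maximal cubes $Q$ with $\ell(Q)\le t$ and $|\langle b\rangle_Q\cdot\zeta|<c$, and call the rest $E'$. Then $c\,\sigma(R)\le\int_{E'}|b|\,d\sigma$, so $\sigma(E')\gtrsim1$. By Proposition \ref{p:grad} for $L^\top$, on a subset $E_R$ of at least half the measure of $E'$ both $M(b1_R)$ and $\sup_{Q\in\T\cap\dd_R}\mm_Q(v)1_Q$ are $\lesssim1$. Finally, $F=0$ on $B_Q^*$ when $\ell(Q)\ll t$, which gives \eqref{e:veq}.
\end{proof}

Fix $\eps\in(0,1)$. We shall verify the condition of Lemma \ref{l:lcv}. We use small parameters $\gamma,\vartheta,\eps_2,\eta,\tau$ and large parameters $K,N$, which will be chosen in the order
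\[
\gamma,\quad\vartheta,\quad K,\quad\eps_2,\quad N,\quad\eta,\quad\tau .
\]
Until the end of Section \ref{s:layers}, implicit constants may depend on $\eps$, but not on these parameters unless indicated.

By Lemma \ref{l:calm}, it suffices to bound the mass of the $\eps$-nonconvex cubes of an $\eta$-calm tree $\T$ by a multiple of the measure of its top. For each such cube $I$ choose a subcube $I'\ni y_I$ with $\ell(I')\approx\eps\ell(I)$ and $B_{I'}\subset B(y_I,\eps\ell(I)/2)$. Let $\xi_I$ and $\psi_I$ be given by Lemma \ref{l:rank} for $B_{I'}$, with $\eps_1=c_1^2/2$.

Split the cubes into classes, whose number depends only on the parameters, so that in each class:
\begin{itemize}
\item $\xi_I$ equals a fixed $\xi$;
\item $|(z_I-y_I)/(2\ell(I))-e|\le\vartheta<\eps/2$ for a fixed vector $e$ with $|e|\le1/2$;
\item $I_1\subsetneq I_2$ implies $\ell(I_1)\le\tau^2\ell(I_2)$.
\end{itemize}
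Fix a class and a cube $R$ in it, and let $v,b,E_R$ be as in Lemma \ref{l:test}. By Lemma \ref{l:pack}, we need only bound, by a multiple of $\sigma(R)$, the mass of the cubes $I\subset R$ of the class which meet $E_R$. We may discard those with $\ell(I)>c_1\ell(R)$. For the others, the choice of $\eps_1$ gives
\[
\Big|\langle b\rangle_I\cdot\int\nabla^{k-1}(\psi_Ia)\,d\sigma\Big|\gtrsim\sigma(I).
\]

Discard also those $I$ having a descendant $Q$, at most $s_0$ generations below, with $|\langle b\rangle_Q-\langle b\rangle_I|>1/s_0$. They have mass $\lesssim_{s_0}\sigma(R)$. Indeed, by \eqref{e:vbound} the martingale of $b$, stopped $s_0$ generations below the tree of cubes of $\T\cap\dd_R$ meeting $E_R$, is bounded, and its differences are orthogonal. Let $\B$ be the remaining family. On $E$, the function $\nabla^{k-1}\psi_I$ is supported in $I$ and has Lipschitz constant $\lesssim1/\ell(I)$. So, for a fixed large $s_0$,
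\[
\Big|\int b\cdot\nabla^{k-1}(\psi_Ia)\,d\sigma\Big|\gtrsim\sigma(I),\qquad I\in\B .
\]

For $I\in\B$ put
\[
H_I(X)=\theta_I\,\ell(I)\int_0^1\psi_I(X-t\ell(I)e)\,dt\ a,
\]
with a scalar $\theta_I$. Writing $\partial_e=e\cdot\nabla$, we have $\partial_eH_I=\theta_I\big(\psi_I-\psi_I(\cdot-\ell(I)e)\big)a$. The support of the second term lies in the ball of radius $\eps\ell(I)$ about $(y_I+z_I)/2$, so it misses $E$. We can therefore choose $|\theta_I|\lesssim1$ so that $\int b\cdot\nabla^{k-1}\partial_eH_I\,d\sigma=2\sigma(I)$. Define
\[
F_I=-\dv(A_I^\top DH_I),\qquad\Phi_I=(-\dv)^{k-1}F_I .
\]
These functions are supported in $B_I^*$, and $|F_I|\lesssim\ell(I)^{-1}$, $\int F_I=0$, $|\Phi_I|\lesssim\ell(I)^{-k}$. Since $I$ is frozen, \eqref{e:vbound} and \eqref{e:veq} give, for small $\eta$,
\begin{equation}\label{e:force}
\int\Phi_I\cdot\partial_ev=-\int A_IDv\cdot D\partial_eH_I=\big(2+O(\eta^{1/2})\big)\sigma(I)\ge\sigma(I).
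\end{equation}

\subsection{The layers}\label{s:layers}
Fix $c_2\in(0,1)$ such that $\sigma(\frac14B_P)\ge2c_2\sigma(P)$ for all $P\in\dd$. Given $J\in\B$, let $\LL_0=\{J\}$, and let $\LL_{i+1}$ consist of the maximal cubes of $\B$ strictly contained in a cube of $\LL_i$. We claim that
\begin{equation}\label{e:claim}
\sigma\Big(J\setminus\bigcup_{I\in\LL_N}I\Big)\ge\frac{c_2}{30}\,\sigma(J).
\end{equation}
The cubes of $\B\cap\dd_J$ meeting this set have mass at most $N\sigma(J)$. So by Lemma \ref{l:pack}, \eqref{e:claim} bounds the mass of $\B$ and proves Theorem \ref{t:main}. Suppose that \eqref{e:claim} fails.

\smallskip\noindent\emph{Step 1: separating the layers.}
For $0\le i<N$, delete each $I\in\LL_{i+1}$ with $\dist(I,E\setminus\hat I)<\tau\ell(\hat I)$, where $\hat I\in\LL_i$ contains $I$, together with its subcubes. By \eqref{e:thin} this loses measure $\lesssim N\tau^{a_1}\sigma(J)$. Then keep only finitely many cubes of $\LL_N$, and their ancestors in the other layers. For small $\tau$ we can arrange that $G=\bigcup_{I\in\LL_N}I$ satisfies $\sigma(J\setminus G)\le c_2\sigma(J)/10$.

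Let $P\in\LL_j$ and $I\in\LL_i$, and suppose that $B_I^*$ meets $B(x_P,K\ell(P))$. If $K\tau$ is small, then
\begin{equation}\label{e:sep}
\ell(P)\lesssim\tau\ell(I)\quad\text{if }i<j,\qquad\qquad\ell(I)\lesssim K\tau\ell(P)\quad\text{if }i>j .
\end{equation}
This is clear when the cubes are nested. Otherwise let $P'$ be the ancestor, in the earlier of the two layers, of the cube from the later one. The later cube has length at most $\tau^2\ell(P')$, and $\tau\ell(P')\le|x_I-x_P|\le C_*\ell(I)+K\ell(P)$. These two facts give \eqref{e:sep}.

\smallskip\noindent\emph{Step 2: two averages of potentials.}
Form the function $d$ and the balls $B_s$ of \eqref{e:d}, with top cube $J$ and $\mathcal P=\LL_N$. Let
\[
d\nu=\sum_{s\in\mathcal S_\partial}d_s^{-1}1_{5B_s}\,dX,
\]
a measure of total mass $\lesssim\sigma(J)$. Let $w_i$ and $g_i$ be the potential and a flux of $\sum_{I\in\LL_i}F_I$. By Lemma \ref{l:pot}, Proposition \ref{p:grad} and \eqref{e:balls},
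\[
\int_J|g_i|^q\,d\sigma+\int|Dw_i|^q\,d\nu\lesssim\sigma(J).
\]
Apply Lemma \ref{l:james} to the pairs $(g_i,Dw_i)$, $i=2,4,\dots,N$, with $N=N(\eps_2)$ even. We get index sets $\alpha,\beta$ and an odd $j$ with $\max\alpha<j<\min\beta$, such that $w=w_\alpha-w_\beta$ and $g=g_\alpha-g_\beta$ satisfy
\begin{equation}\label{e:close}
\int_J|g|^q\,d\sigma+\int|Dw|^q\,d\nu\le\eps_2^q\,\sigma(J).
\end{equation}
Here and below a subscript $\alpha$ or $\beta$ denotes the mean over those layers. Thus \eqref{e:flux} holds with $F=F_\alpha-F_\beta$. Put
\[
\Theta=\sum_{s\in\mathcal S_\partial}\sum_{l=0}^kd_s^{\,l-k-1}|\nabla^lw|\,1_{B_s}+\sum_{s\in\mathcal S_\circ}|\nabla A|\,|Dw|\,1_{B_s}.
\]
Then $\int\Theta\lesssim(\eps_2+\eta)\sigma(J)$. For the first sum use \eqref{e:poinc} and \eqref{e:close}. For the second use \eqref{e:int}, \eqref{e:balls} and Proposition \ref{p:grad}.

\smallskip\noindent\emph{Step 3: a cube on which $w$ is nearly a polynomial.}
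By Chebyshev's inequality, with suitable constants, each of the conditions
\begin{equation}\label{e:P}
\begin{gathered}
\mm_P(w)\lesssim1,\qquad\inf_PM(g1_J)\lesssim\eps_2,\\
\int_{B_P}\Theta\lesssim(\eps_2+\eta)\sigma(P),\qquad\sigma(P\setminus G)\le c_2\sigma(P)
\end{gathered}
\end{equation}
fails only on a subfamily of $\LL_j$ of mass at most $\sigma(J)/10$. Fix $P\in\LL_j$ satisfying all four, and put $\ell=\ell(P)$.

Let $\varphi$ be as in \eqref{e:weaksol} for $Q=P$, so that $|\nabla^{k-1}\varphi|\lesssim K$. We estimate the terms in \eqref{e:flux}. By Step 1, $E\cap\supp\varphi\subset J$, so $g$ contributes $O(K^{n+1}\eps_2\ell^n)$. By \eqref{e:sep}, $|F_\alpha|\lesssim\tau/\ell$ on $\supp\varphi$. For a cube $I$ in a layer of $\beta$, the cancellation of $F_I$, \eqref{e:sep} and \eqref{e:ext} give
\[
\Big|\int_\Omega F_I\cdot\nabla^{k-1}\varphi\Big|\lesssim K(\tau+\eta)\sigma(I).
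\]
Altogether $|\E(\varphi,w)|\lesssim K^{n+2}(\eps_2+\tau+\eta)\ell^n$.

Take $K=K(\vartheta)$ from Lemma \ref{l:poly}. For small $\eps_2,\eta,\tau$ that lemma applies to $w$ and $P$, and gives a polynomial $\pp$. The affine map $\nabla^{k-1}\pp$ is $O(\vartheta\ell)$ at $y_P$ and at $z_P$. By the definition of $e$, it follows that $|\partial_e\nabla^{k-1}\pp|\lesssim\vartheta$. Taylor's formula at $y_P$ now gives
\begin{equation}\label{e:dep}
|\nabla^i\partial_e\pp|\lesssim\vartheta\,\ell^{k-1-i}\quad\text{on }B_P,\qquad i<k .
\end{equation}

\smallskip\noindent\emph{Step 4: a Rellich identity.}
Write $[D,\chi]u=D(\chi u)-\chi Du$ and
\[
\RR_\chi(v,w)=A[D,\chi]\partial_ev\cdot Dw+ADv\cdot[D,\chi]\partial_ew-(\partial_e\chi)\,ADv\cdot Dw .
\]
This expression involves at most $k$ derivatives of $v$ and $w$. Both functions lie in $W^{k+1,2}_{\rm loc}(\Omega)$. So for $\chi\in C_0^\infty(\Omega)$, the identity $\int\partial_e(\chi\,ADv\cdot Dw)=0$ becomes
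\begin{equation}\label{e:rellich}
\E(\chi\partial_ev,w)+\E(v,\chi\partial_ew)=\int\RR_\chi(v,w)-\int\chi\,(\partial_eA)Dv\cdot Dw .
\end{equation}

Summing part of a Whitney partition of unity, as in \cite[Section 4]{HMT}, we obtain $\Psi\in C^\infty(\Omega;[0,1])$ with $\Psi=1$ where $\delta\ge\gamma d$, $\Psi=0$ where $\delta\le c\gamma d$, and $|\nabla^i\Psi|\lesssim\delta^{-i}$. Extend it by zero. Let $\chi_P\in C_0^\infty(B_P;[0,1])$ be a standard cutoff equal to $1$ on $\frac12B_P$, and take $\chi=\chi_P\Psi$. For $I$ in any layer we have $d\lesssim\ell(I)$ on $B_I^*$, and hence
\begin{equation}\label{e:strip}
|B_I^*\cap\Omega\cap\{\Psi\ne1\}|\lesssim\gamma\,\ell(I)^{n+1}.
\end{equation}
Also, by \eqref{e:vbound} and \eqref{e:poinc}, the $L^2$ average of $\n\nabla^iv$ over $B_I^*$ is $\lesssim\ell(I)^{k-i}$ for $i\le k$.

By \eqref{e:veq}, the left side of \eqref{e:rellich} equals $\int(\Phi_\alpha-\Phi_\beta)\cdot\chi\partial_ev$. The term with $\Phi_\alpha$ is $O(\tau\sigma(P))$, by \eqref{e:sep}. If $I$ is in a layer of $\beta$ and $B_I^*$ meets $B_P$, then \eqref{e:force}, \eqref{e:sep} and \eqref{e:strip} give
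\[
\int\Phi_I\cdot\chi\partial_ev\ge\big(\chi_P(x_I)-C\gamma^{1/2}-CK\tau\big)\sigma(I).
\]
In each such layer these cubes have mass $\lesssim\sigma(P)$. Those meeting $G\cap\frac14B_P$ have mass at least $c_2\sigma(P)$, and satisfy $\chi_P(x_I)=1$. Thus the left side of \eqref{e:rellich} has absolute value at least
\begin{equation}\label{e:lower}
\big(c_2-C\gamma^{1/2}-CK\tau\big)\sigma(P).
\end{equation}

We turn to the right side. Each $Q_s$ meets $E_R$. So \eqref{e:vbound}, \eqref{e:poinc} and \eqref{e:int} show that, on $B_P\cap\supp\Psi$,
\[
|\nabla^iv|\lesssim_\gamma d^{\,k-i},\qquad|\nabla^i\chi|+|\nabla^i\chi_P|\lesssim_\gamma d^{-i}\quad(i\le k),\qquad|\nabla A|\lesssim_\gamma d^{-1}.
\]
The set $B_P\cap\{\delta\le\gamma d\}$ is covered by the balls $B_s$ with $s\in\mathcal S_\partial$. Hence
\[
|\RR_\chi(v,w)-\Psi\RR_{\chi_P}(v,w)|+|\chi(\partial_eA)Dv\cdot Dw|\lesssim_\gamma\Theta\,1_{B_P},
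\]
and by \eqref{e:P} the integral of this is $\lesssim_\gamma(\eps_2+\eta)\sigma(P)$. Lemma \ref{l:poly} gives
\[
\int\Psi\,|\RR_{\chi_P}(v,w-\pp)|\lesssim_\gamma\vartheta\,\sigma(P).
\]

There remains $\int\Psi\RR_{\chi_P}(v,\pp)$. Replacing $\Psi\bar A$ by the constant $A_P$ in it costs $O((\gamma^{1/2}+\eta^{1/2})\sigma(P))$, by \eqref{e:strip} and the Cauchy--Schwarz inequality. After this replacement the first and third terms cancel, because $D\pp$ is constant and
\[
\int_{\ree}[D,\chi_P]\partial_ev=\int_{\ree}(\partial_e\chi_P)\,Dv .
\]
(This is clear for smooth $v$, and extends to $W^{k,2}_{\rm loc}$.) The second term is $O(\vartheta\sigma(P))$ by \eqref{e:dep}. Comparing with \eqref{e:lower}, we obtain
\[
c_2\le C\big(\gamma^{1/2}+\eta^{1/2}+K\tau\big)+C_\gamma\big(\vartheta+\eps_2+\eta\big).
\]
With the parameters chosen in the stated order, this is false. So \eqref{e:claim} holds, and Theorem \ref{t:main} is reduced to Proposition \ref{p:grad}.

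\subsection{Proof of Proposition \ref{p:grad}}\label{s:grad}
Let $w$ be the potential of $F$, with flux $g$, and put
\[
f=Dw,\qquad\lambda=F1_\Omega\,dX-g\,\sigma,\qquad\hh(x)=\sup_{r>0}r^{-n}|\lambda|(B(x,r)).
\]
By Lemma \ref{l:pot}, $\hh\lesssim1+Mg$, so $\int_R\hh^q\,d\sigma\lesssim\sigma(R)$. Let $\kappa_Q=\fint_{B_Q^*}|f|$ and $\kappa^\sharp=\sup_{Q\in\T\cap\dd_R}\kappa_Q1_Q$. By Lemma \ref{l:pot}(ii) we have $\kappa_R\lesssim1$, and by (iii) it suffices to estimate $\kappa^\sharp$.

We shall find $C_1\approx1$ such that, for small $\epsilon,\eta$ and $t\ge1+\kappa_R$,
\begin{equation}\label{e:goodl}
\sigma\{\kappa^\sharp>C_1t,\ \hh\le\epsilon t\}\lesssim(\epsilon+\eta^{1/2})\,\sigma\{\kappa^\sharp>t\}.
\end{equation}
The proposition follows by integrating against $t^{q-1}dt$ over bounded intervals and absorbing.

Call $Q\in\T$ \emph{light} if $\hh\le\epsilon t$ somewhere on $Q$. Let $R'$ be a maximal cube of $\T\cap\dd_R$ with $\kappa_{R'}>t$. We may assume that $R'$ is light. Then $R'\ne R$ and $\kappa_{R'}\lesssim t$. Write $\ell'=\ell(R')$.

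\smallskip\noindent\emph{Step 1: reduction to a first order equation.}
Let $h=\bar A^\top f\in L^2(\ree)$. By \eqref{e:flux}, $(-\dv)^kh=(-\dv)^{k-1}\lambda$ in $\ree$. Let $\Sym$ be the orthogonal projection of $\operatorname{Hom}(\ree,V_{k-1})$ onto $V_k$. By the second description of $V_\xi$, it maps $\{T:T\xi=0\}$ onto $V_k\ominus V_\xi$. The pseudo-inverse of this restriction is a smooth even symbol of degree $0$; let $\Pi$ be the corresponding Calder\'on--Zygmund operator.

With $u_0=\nabla(-\Delta)^{-1}\lambda$, define
\[
h'=u_0+\Pi(h-\Sym u_0)=\Pi h+\Gamma_0*\lambda,
\]
where $\Gamma_0$ is an odd kernel. Since $\dv^k(h-\Sym u_0)=0$, we have
\begin{equation}\label{e:first}
-\dv h'=\lambda,\qquad\Sym h'=h .
\end{equation}
Indeed, comparison of symbols gives the first identity and $\Delta^k(\Sym h'-h)=0$, while the averages of $|h|+|h'|$ over large balls tend to zero. For $k=1$ we simply have $h'=h$.

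Put $\mathbf f=(f,h')$. If $Q$ is light and $\mm_Q(w)\lesssim t$, the standard kernel estimates show that
\begin{equation}\label{e:bmo}
\mathbf f\text{ has mean oscillation }\lesssim t\text{ on }B(x_Q,r)\text{ for all }r\ge\ell(Q).
\end{equation}

\smallskip\noindent\emph{Step 2: a Lipschitz graph.}
Let $c_0=1/(12\sqrt{n+1})$. The \emph{stopping cubes} are the maximal light cubes $P\subset R'$ with
\[
|(S_{\ell(P)}-S_{\ell'})\mathbf f(x_P)|>c_0t .
\]
We shall apply Lemma \ref{l:poly} to $w/t$, with a fixed $\vartheta\ll c_0$ and $M_0\approx C_1$. For small $\epsilon,\eta$, it applies at any light $Q$ such that $\kappa_{Q'}\le C_1t$ whenever $Q\subset Q'\subset R$. Let $Z_Q=tD\pp$ be the resulting constant tensor, and $Z=Z_{R'}$. Then $t/2\le|Z|\le\kappa_{R'}+t$. Choose $C_1\approx1$ so that $\kappa_{R'}+2t\le C_1t$.

We claim that every light $Q\subset R'$ which is not strictly contained in a stopping cube satisfies
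\begin{equation}\label{e:ind}
\kappa_Q\le C_1t,\qquad|Z_Q-Z|\le2c_0t .
\end{equation}
This holds for $R'$. Suppose that it holds for the strict ancestors of $Q$ in $R'$, and let $\hat Q$ be its parent. Then $S_{\ell(\hat Q)}f(x_{\hat Q})=Z_{\hat Q}+O(\vartheta t)$ and $S_{\ell'}f(x_{\hat Q})=Z+O(\vartheta t)$. As $\hat Q$ is not a stopping cube, $\fint_{B_Q^*}|f-Z|\le(c_0+C\vartheta)t$. This gives the first bound in \eqref{e:ind}, and Lemma \ref{l:poly} then gives the second.

By \eqref{e:ind}, to prove \eqref{e:goodl} it suffices to show that any nonempty finite family $\mathcal P$ of stopping cubes has mass $\lesssim(\epsilon+\eta^{1/2})\sigma(R')$.

For distinct $P,P'\in\mathcal P$, let $Q\supset P$ be the smallest cube with $x_{P'}\in B_Q^*$. Then $Q\subset R'$ and $\ell(Q)\lesssim|x_P-x_{P'}|$. Lemma \ref{l:poly} gives $|Z_Q(x_P-x_{P'})|\le2\vartheta t\ell(Q)$, so
\[
|Z(x_P-x_{P'})|\le3c_0t\,|x_P-x_{P'}| .
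\]
The operator norm of $Z:\ree\to V_{k-1}$ is at least $6c_0t$. If it is attained at the unit vector $\xi_0$, then $|\xi_0\cdot(x_P-x_{P'})|\le\frac12|x_P-x_{P'}|$. Thus the centers $x_P$, $P\in\mathcal P$, lie on a $1$-Lipschitz graph $\Sigma$.

By \eqref{e:bmo}, the function $(S_{\ell(P)}-S_{\ell'})\mathbf f$ has Lipschitz constant $\lesssim t/\ell(P)$ on $B_P$. So there are disjoint sets $\Sigma_P\subset\Sigma\cap B_P$ with
\begin{equation}\label{e:big}
H^n(\Sigma_P)\gtrsim\sigma(P),\qquad|(S_{\ell(P)}-S_{\ell'})\mathbf f|\ge c_0t/2\quad\text{on }\Sigma_P .
\end{equation}

\smallskip\noindent\emph{Step 3: smoothing the coefficients.}
Form $d$ and the balls $B_s$ of \eqref{e:d} for $R'$ and $\mathcal P$. If $d_s\ge\ell'$, put $A_s=A_{R'}$. Otherwise put $A_s=A_{Q_s}$ for $s\in\mathcal S_\partial$, and $A_s=\fint_{B_s}A$ for $s\in\mathcal S_\circ$. Let $A'=\sum\chi_sA_s$, where $\{\chi_s\}$ is a smooth partition of unity subordinate to the $\frac12B_s$. Then $A'$ is smooth, takes values in $\K$, and equals $A_{R'}$ where $d\ge2\ell'$.

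For relevant $s$ let $o_s=\fint_{B_s}|\bar A-A_s|$. If $s\in\mathcal S_\circ$ and $d_s<\ell'$, Poincar\'e's inequality gives $d_s^no_s\lesssim\int_{B_s}|\nabla A|$, and $|f|\lesssim t$ on $B_s$ by \eqref{e:int}. For the other relevant $s$ we have $o_s\lesssim\eta$, the $L^2$ average of $f$ on $B_s$ is $\lesssim t$, and $\sum d_s^n\lesssim\sigma(R')$.

Let $\pi_0=(\mathrm{Id}-\Sym)S_{\ell'}h'(x_{R'})$. The stopping rule, \eqref{e:first} and \eqref{e:bmo} show that $\fint_{B_s}|h'-\pi_0|\lesssim t$ for relevant $s$. Moreover $|A_s-A_{s'}|\lesssim o_s+o_{s'}$ when $\frac12B_s$ meets $\frac12B_{s'}$. Put $h_0=(A'-\bar A)^\top f$. From \eqref{e:balls} we conclude that
\begin{equation}\label{e:small}
\int|\nabla A'|\big(|f|+|h'-\pi_0|\big)+\int_{\{d<2\ell'\}}\frac{|h_0|}{d}\lesssim\eta^{1/2}t\,\sigma(R').
\end{equation}
Since $R'$ is frozen and $\mm_{R'}(w)\lesssim t$, summing over annuli also gives
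\begin{equation}\label{e:far}
\int_{\{d\ge2\ell'\}}\frac{\ell'\,|h_0(Y)|}{(\ell'+|Y-x_{R'}|)^{n+2}}\,dY\lesssim\eta^{1/2}t .
\end{equation}

\smallskip\noindent\emph{Step 4: a parametrix.}
Fix $P\in\mathcal P$ and $y\in\Sigma_P$, and let $\varsigma(Y)=(\phi_{\ell(P)}-\phi_{\ell'})(y-Y)$. The components of $(S_{\ell(P)}-S_{\ell'})f(y)$ are the integrals $\int\varsigma\,T\cdot f$, with $T$ a constant tensor. Those of $(S_{\ell(P)}-S_{\ell'})\Pi h(y)$ are
\[
\int A'\,\Pi^\top(\varsigma T)\cdot f-\int\Pi^\top(\varsigma T)\cdot h_0 .
\]
So we must study $\int W_{A'(Y)}(Y)\cdot f(Y)\,dY$, where for $\sA\in\K$ the field $W_\sA$ is either $\varsigma T$ or $\sA\,\Pi^\top(\varsigma T)$.

Let $\curl f=(\partial_i(fe_j)-\partial_j(fe_i))_{i,j}$, where $\{e_i\}$ is the standard basis. This vanishes in $\ree$ because $f=Dw$. The symbol of $\curl$ on $V_k$ has kernel $V_\xi$, and ellipticity gives $V_k=\sA V_\xi\oplus(V_k\ominus V_\xi)$. Decomposing Fourier transforms accordingly, we can write
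\[
W_\sA=\sA\nabla U_\sA+\curl^*U'_\sA,\qquad\text{with }\nabla U_\sA\text{ taking values in }V_k .
\]
Here $U_\sA$ and $U'_\sA$ are convolutions of $\varsigma$ with odd kernels depending smoothly on $\sA$.

Now substitute $\sA=A'(Y)$. Because $\nabla U_\sA$ is symmetric, \eqref{e:first} gives
\[
A'\nabla U_\sA\cdot f=\nabla U_\sA\cdot(h_0+h'-\pi_0).
\]
Apply the chain rule to $Y\mapsto U_{A'(Y)}(Y)$ and $Y\mapsto U'_{A'(Y)}(Y)$, which are smooth and $O(|Y|^{-n-1})$ at infinity. Using $-\dv(h'-\pi_0)=\lambda$ and $\curl f=0$, we obtain
\begin{multline*}
\int W_{A'}\cdot f=\int U_{A'}\cdot d\lambda+\int(\nabla U_\sA)|_{A'}\cdot h_0\\
+\int(\partial_\sA U_\sA)|_{A'}\star\nabla A'\star(h'-\pi_0)+\int(\partial_\sA U'_\sA)|_{A'}\star\nabla A'\star f,
\end{multline*}
where $\star$ denotes fixed contractions of tensors.

We have thus written $(S_{\ell(P)}-S_{\ell'})\mathbf f(y)$ as a sum of boundedly many terms of two kinds. Those of the first kind, which include the one coming from $\Gamma_0*\lambda$, have the form
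\[
\int\big((S_{\ell(P)}-S_{\ell'})\Gamma_Y\big)(y-Y)\,d\rho(Y),\qquad|\rho|\le|\lambda|+|\nabla A'|\big(|f|+|h'-\pi_0|\big)\,dY .
\]
The kernels $\Gamma_Y$ are as in Lemma \ref{l:weak}, and neither they nor $\rho$ depend on $P$ or $y$. The part of $\lambda$ outside $2B_{R'}^*$ contributes $O(\epsilon t)$, since $R'$ is light. By \eqref{e:small}, the rest of $\rho$ has total variation $\lesssim(\epsilon+\eta^{1/2})t\sigma(R')$.

The terms of the second kind are those containing $h_0$. They are bounded by a multiple of
\[
\int\frac{|h_0(Y)|}{(\ell(P)+|y-Y|)^{n+1}}\,\min\Big(1,\frac{\ell'}{|y-Y|}\Big)\,dY .
\]
Note that $\ell(P)+|y-Y|\gtrsim d(Y)+|y-Y|$. By \eqref{e:far}, the region $\{d\ge2\ell'\}$ contributes $O(\eta^{1/2}t)$. By \eqref{e:small}, the contribution of $\{d<2\ell'\}$ has integral $\lesssim\eta^{1/2}t\sigma(R')$ over $y\in\bigcup_P\Sigma_P$.

For small $\epsilon$ and $\eta$, the contributions which are $O(\epsilon t)$ or $O(\eta^{1/2}t)$ total less than $c_0t/4$. Hence \eqref{e:big}, Lemma \ref{l:weak} and Chebyshev's inequality yield
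\[
\sum_{P\in\mathcal P}\sigma(P)\lesssim H^n\Big(\bigcup_{P\in\mathcal P}\Sigma_P\Big)\lesssim(\epsilon+\eta^{1/2})\,\sigma(R').
\]
This proves \eqref{e:goodl}, and with it Proposition \ref{p:grad} and Theorem \ref{t:main}.\qed

\section{Uniform domains: proof of Theorem \ref{t:unif}}\label{s:unif}

It suffices to show that, for small $\eps_0$, a ball $B(y,s)$ satisfying \eqref{e:osc} contains a ball of radius $\eps_0s$ disjoint from $\overline\Omega$. Suppose that this fails for a sequence $\eps_j\to0$, with all other constants fixed. Rescale the offending ball to $B(0,r_j)$, where $r_j=\eps_j^{-1/(2n+2)}\to\infty$. Then $0\in E_j$, $\diam E_j\to\infty$,
\begin{equation}\label{e:oscj}
\int_{B(0,r_j)\cap\Omega_j}\osc_{A_j}\,dX\le\eps_j^{1/2},
\end{equation}
and $B(0,r_j)\setminus\overline{\Omega_j}$ contains no ball of radius $\eps_jr_j\to0$. Along a subsequence, $E_j\to E_\infty$ and $\sigma_j\rightharpoonup\mu$. Put $\Omega_\infty=\ree\setminus E_\infty$.

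\smallskip\noindent\emph{The limit domain.}
A closed ball in $\Omega_\infty$ eventually misses $E_j$ and cannot lie outside $\overline{\Omega_j}$, so it eventually lies in $\Omega_j$. Hence corkscrew balls and Harnack chains pass to the limit, and $\Omega_\infty$ is a 1-sided CAD with $\overline{\Omega_\infty}=\ree$.

\smallskip\noindent\emph{The limit operator.}
By \eqref{e:oscj}, the mean oscillation of $A_j$ on $B(X,\delta_\infty(X)/10)$ tends to zero for each $X\in\Omega_\infty$. Since $\Omega_\infty$ is connected and $|E_\infty|=0$, a subsequence of $\bar A_j$ converges in $L^2_{\rm loc}(\ree)$ to a constant $\sA$. It satisfies \eqref{e:ell} for test functions supported in a small ball, and so, by scaling, for all test functions. Let $L_\infty$ be the corresponding operator.

\smallskip\noindent\emph{The limit of solutions.}
Fix $\varphi\in C_0^\infty(\ree;\mathbb R^m)$, and let $\varphi+z_j$ be the solution in $\Omega_j$. Then $\|Dz_j\|_2\lesssim\|D\varphi\|_2$. By \eqref{e:poinc}, a subsequence of $z_j$ converges to some $z$, weakly in $W^{k,2}_{\rm loc}$ and strongly in $W^{k-1,2}_{\rm loc}$. Clearly $L_\infty(\varphi+z)=0$ in $\Omega_\infty$. Passing to the limit in \eqref{e:poinc} gives, for $i\le k$ and $t>0$,
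\[
\|\nabla^iz\|_{L^2(\{\delta_\infty<t\})}\lesssim t^{k-i}\|D\varphi\|_2 .
\]
Cutting $z$ off near $E_\infty$ and near infinity therefore produces a bounded sequence in $\Y(\Omega_\infty)$ which converges to $z$ locally in $\Omega_\infty$. So $z\in\Y(\Omega_\infty)$, and $\varphi+z$ is the solution $u_\varphi$ for $L_\infty$.

If the radii in the definition of $\mathcal C$ are restricted to a compact subset of $(0,\infty)$, the maximal functions of $\nabla^{k-1}(\varphi+z_j)$ are continuous on $\ree$ and converge locally uniformly. Since $\sigma_j\rightharpoonup\mu$, estimate \eqref{e:dir} passes to the limit for these restricted maximal functions. By monotone convergence it holds for $L_\infty$. The same argument applies to $L_\infty^\top$.

For a single equation the last statement needs no assumption on $L_j^\top$. Indeed, as a differential operator, $L_\infty^\top$ equals $L_\infty$ in the real case and its complex conjugate in the complex case.

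Constant coefficients satisfy Hypothesis \ref{h:coef}, and Theorem \ref{t:main} was proved under \eqref{e:dir}. So $\Omega_\infty$ is chord-arc, which is impossible because $\overline{\Omega_\infty}=\ree$.\qed

\end{document}
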